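\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\e}[1]{\,{\rm e}^{#1}\,}
\newcommand{\ii}{{\rm i}}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Spectral gap in quantum ferrimagnets]{Spectral gap and decay of correlations in quantum Heisenberg ferrimagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isotropic Heisenberg antiferromagnet on $\bbZ^d$ with different spins on the two sublattices. For all such spins and all $d\geq2$, we prove that raising the total spin above its ground state value costs an energy with an explicit, volume-independent lower bound. The model therefore has a magnetisation plateau, and its ground state correlations decay exponentially without any external field. This is a case of a quantitative Lieb--Mattis theorem, which locates every level spacing up to an error that does not depend on the spins. We also treat disordered couplings. The proofs rely on stable polynomials and on a bound for the Hessian of the ratio of two ground states.
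\end{abstract}

\maketitle

\section{Setting and results}

Lieb and Mattis \cite{LM} showed in 1962 that a bipartite Heisenberg antiferromagnet with unequal sublattices has ground states of macroscopic total spin, and that the energy increases strictly with the spin beyond this value. Their argument gives no bound on the increments. Spin-wave theory predicts that the first increment stays positive in the thermodynamic limit. This is the \emph{optical gap} of a ferrimagnet, and it is the width of a plateau in the magnetisation curve. It has been computed by many numerical and expansion methods \cite{BMY,YBM,ZO}; see \cite{Iva} for a review. To our knowledge its existence has not been proved for the isotropic model with uniform couplings. The model is not frustration-free, and it is not a small perturbation of a product state, as methods such as \cite{Yar} require.

Non-perturbative bounds are available in the presence of an ordering field. Bj\"ornberg and Ueltschi \cite{BU} used random loops to show that such a field makes transverse correlations decay exponentially, in space and in imaginary time. More recently, a spectral gap proportional to the field was derived from the Lee--Yang theorem of \cite{Asa,SF} by Rayudu and Takahashi \cite{RT} and by Bravyi, Gosset, Liu and Wong \cite{BGLW}; see also Wei \cite{Wei}. For an antiferromagnet the field must be staggered, and all these bounds vanish with it. We show that the imbalance between the sublattices can take the place of this field.

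Let $\Lambda=A\cup B$ be a finite set, partitioned into two non-empty sublattices. Sites of $A$ carry spin $s_A$ and sites of $B$ carry spin $s_B$, where $s_A,s_B\in\{\frac12,1,\frac32,\dots\}$. The Hamiltonian is
\be\label{ham}
H=\sum_{a\in A}\sum_{b\in B}J_{ab}\,\bigl(S^1_aS^1_b+S^2_aS^2_b+S^3_aS^3_b\bigr),\qquad J_{ab}\geq0 .
\ee
We always assume that the pairs with $J_{ab}>0$ form a connected graph. We put
\[
M_0=s_A|A|-s_B|B|,\qquad M_1=s_A|A|+s_B|B|,
\]
and we label the sublattices so that $M_0\geq0$. Let $E(M)$ be the lowest eigenvalue of $H$ in the sector where $S^3_{\rm tot}=\sum_xS^3_x$ equals $M$. The Lieb--Mattis theorem states that this eigenvalue is simple in its sector, and that the eigenvector $\psi_M$ has total spin $\max(|M|,M_0)$. Further, $E(M)$ is constant for $|M|\leq M_0$ and strictly increasing in $|M|$ for $|M|\geq M_0$. The optical gap is
\[
\Delta_\Lambda=E(M_0+1)-E(M_0).
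\]

The main example is the torus $\Lambda=(\bbZ/L\bbZ)^d$, with $L\geq4$ even, and with $A$ and $B$ its even and odd sites. Let
\[
\kappa_2=16/\pi^2,\qquad \kappa_d=\sqrt{2d}\quad\text{for }d\neq2 .
\]

\begin{theorem}\label{thm lattice}
On the torus, let $J_{ab}=1$ for nearest neighbours and $J_{ab}=0$ otherwise, and let $s_A\geq s_B$. Then for all $M_0\leq M<M_1$,
\be\label{curve}
\Bigl|E(M+1)-E(M)-\frac{4d\,(M+1)}{L^d}\Bigr|\leq\kappa_d .
\ee
In particular,
\be\label{optical}
\Delta_\Lambda\geq 2d\,(s_A-s_B)-\kappa_d .
\ee
The right side is positive for all $s_A>s_B$ if $d\geq2$, and for $s_A-s_B\geq1$ if $d=1$.
\end{theorem}

For the spins $(1,\frac12)$ the bound exceeds $0.37$ on the square lattice and $0.55$ on the cubic lattice. The number $2d(s_A-s_B)$ is the prediction of linear spin-wave theory, so by \eqref{curve} this prediction is correct up to an error that does not depend on the spins. Since $E(M+1)-E(M)$ is the field at which the magnetisation steps from $M$ to $M+1$, the same is true of the whole classical magnetisation curve. The coherent state bounds of Lieb \cite{Lieb} control the energy per site, and they do not resolve individual spacings.

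Theorem \ref{thm lattice} follows from a comparison with the mean-field model. We call the couplings \emph{symmetric} if there is a group of permutations of $\Lambda$ that preserves $A$, $B$ and $J$, and that is transitive on $A$ and on $B$. Let $\bar J=\frac1{|A||B|}\sum_{a,b}J_{ab}$. We write $J-\bar J$ for the $A\times B$ matrix with entries $J_{ab}-\bar J$, and $\|\cdot\|_1$ for the trace norm (the sum of the singular values).

\begin{theorem}\label{thm symmetric}
For symmetric couplings and all $M_0\leq M<M_1$,
\[
\bigl|E(M+1)-E(M)-\bar J\,(M+1)\bigr|\leq\frac{\|J-\bar J\|_1}{\sqrt{|A||B|}} .
\]
\end{theorem}

This also applies when the imbalance comes from the geometry. Suppose that $J$ is the adjacency matrix of a symmetric graph with degree $n_A$ on $A$ and $n_B$ on $B$. Then $\bar JM_0=s_An_B-s_Bn_A$ and $\|J-\bar J\|_1\leq\|J\|_1\leq\sqrt{n_A|A||B|}$. The Lieb lattice in three dimensions has $n_A=2$ and $n_B=6$. With spin $\frac12$ at every site we get $\Delta_\Lambda\geq2-\sqrt2$.

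Our next result needs no symmetry, at the price of a stronger condition. It covers every realisation of a quenched disordered system.

\begin{theorem}\label{thm disorder}
Let $h_A,h_B,\nu>0$ be such that, for all $a\in A$ and $b\in B$,
\be\label{fields}
s_B\sum_{b'}J_{ab'}\leq h_A,\qquad s_A\sum_{a'}J_{a'b}\geq h_B,\qquad \sum_{a'}J_{a'b}^2\leq\nu^2 .
\ee
If $\sqrt{h_B}>\sqrt{h_A}+\sqrt{2\nu}$, then $\Delta_\Lambda\geq\frac12(h_B-h_A)$.
\end{theorem}

For instance, let the nearest-neighbour couplings on the torus take arbitrary values in $[1,\lambda]$. Then $\Delta_\Lambda\geq d(s_A-\lambda s_B)$ as soon as $\sqrt{s_A}-\sqrt{\lambda s_B}>(2\lambda^2/d)^{1/4}$.

Finally, the optical gap controls the rest of the spectrum in a uniform field. Such a field has the wrong sign on $B$ for the results of \cite{BU,RT,BGLW}. Let $\langle\cdot\rangle_\Lambda$ denote expectation in $\psi_{M_0}$, the ground state of $H$ whose magnetic moment points in the third direction.

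\begin{theorem}\label{thm decay}
Assume that $M_0>0$.
\begin{itemize}
\item[(a)] For $0<h<\Delta_\Lambda$, the vector $\psi_{M_0}$ is the unique ground state of $H-hS^3_{\rm tot}$, and the spectral gap is exactly $\min(h,\Delta_\Lambda-h)$.
\item[(b)] On the torus, with nearest-neighbour couplings at most $\lambda$, assume that $\Delta_\Lambda\geq\Delta>0$. There are $C,c>0$, depending only on $d,s_A,s_B,\lambda,\Delta$, such that for all observables $F,G$ with supports $X,Y$,
\[
\bigl|\langle FG\rangle_\Lambda-\langle F\rangle_\Lambda\langle G\rangle_\Lambda\bigr|\leq C\,|X|\,|Y|\,\|F\|\,\|G\|\e{-c\,{\rm dist}(X,Y)} .
\]
In particular, writing $\|x\|$ for the graph distance to the origin,
\[
0<(-1)^{\|x\|}\langle S^1_0S^1_x\rangle_\Lambda\leq C\e{-c\|x\|}.
\]
\end{itemize}
\end{theorem}

By Theorem \ref{thm lattice}, part (b) holds uniformly in $L$ for the uniform model whenever $d\geq2$ and $s_A>s_B$. Notice that it concerns a ground state of $H$ itself, which breaks a continuous symmetry.

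In Section \ref{sec stable} we write the ground states as stable polynomials and we bound the Hessian of their ratios. The four theorems are proved in Section \ref{sec proofs}.

\section{Stable polynomials}\label{sec stable}

We write $s_x$ for the spin at $x$, and we put $\sigma_x=1$ on $A$ and $\sigma_x=-1$ on $B$. We identify the Hilbert space with the polynomials in $z=(z_x)_{x\in\Lambda}$ of degree at most $2s_x$ in $z_x$, by means of
\[
S^3_x=s_x-z_x\partial_x,\qquad S^+_x=\sigma_x\partial_x,\qquad S^-_x=\sigma_x\bigl(2s_xz_x-z_x^2\partial_x\bigr).
\]
Inserting this in $S^3_aS^3_b+\frac12(S^+_aS^-_b+S^-_aS^+_b)$ gives
\be\label{diff op}
H=\sum_{a,b}J_{ab}\Bigl[s_As_B-(z_a+z_b)(s_B\partial_a+s_A\partial_b)+\tfrac12(z_a+z_b)^2\partial_a\partial_b\Bigr].
\ee
The sector $M$ consists of the homogeneous polynomials of degree $M_1-M$. In the basis of monomials, $H$ has non-positive off-diagonal elements and it is irreducible in each sector. By the Perron--Frobenius theorem, we can take $\psi_M$ to have a strictly positive coefficient on every monomial of its sector.

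We say that a polynomial is \emph{shift-invariant} if it is unchanged by the substitution $z_x\mapsto z_x+\sigma_x t$, for all $t$. This means that it is annihilated by $S^+_{\rm tot}=\sum_x\sigma_x\partial_x$.

A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. We use two standard facts.
\begin{itemize}
\item[(S1)] Differentiating, giving a real value to a variable, identifying two variables, and taking limits of bounded degree all lead from stable polynomials to stable polynomials or to zero \cite[Lemma 2.4]{Wag}.
\item[(S2)] Let $T$ be a linear operator on the polynomials of degree at most one in each of $z_1,\dots,z_n$. If its symbol $T\prod_i(z_i+v_i)$ is stable in $(z,v)$, then $T$ maps stable polynomials to stable polynomials or to zero (Borcea and Br\"and\'en \cite{BB}).
\end{itemize}

Let $p,q$ be non-zero homogeneous polynomials with non-negative coefficients, and with $\deg p=\deg q+1$. We call $(p,q)$ an \emph{admissible pair} if both are shift-invariant and if $p(z)+w\,q(z)$ is stable in $(z,w)$. By (S1), $p$ and $q$ are then stable.

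\begin{theorem}\label{thm pairs}
Let $M_0\leq M<M_1$ and $x\in\Lambda$. The pairs $(\psi_M,\psi_{M+1})$ and $(\psi_M,\partial_x\psi_M)$ are admissible.
\end{theorem}

The proof is given at the end of this section. It follows a known route: the semigroup preserves stability \cite{Asa,SF,BBL}, and one lets time go to infinity, as in \cite{Wei}.

The next lemma is the main estimate. It says that the mixed second derivatives of $q/p$ are governed by a matrix of \emph{operator norm} at most one. Let $z^\theta$ be the point with coordinates $\theta$ on $A$ and $1-\theta$ on $B$. These points are shifts of each other.

\begin{lemma}\label{lem hessian}
Let $(p,q)$ be admissible and $R=q/p$. Let
\[
\rho=R,\qquad \pi_x=-\partial_xR,\qquad C_{xy}=\partial_x\partial_yR,
\]
all evaluated at $z^\theta$; they do not depend on $\theta\in[0,1]$. Then $\pi_x\geq0$, and
\be\label{sum rules}
\sum_{a}\pi_a=\sum_b\pi_b=\rho,\qquad \sum_{a,b}C_{ab}=2\rho .
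\ee
Moreover, for every real $A\times B$ matrix $K$,
\be\label{trace bound}
\Bigl|\tfrac12\sum_{a,b}K_{ab}C_{ab}\Bigr|\leq\bigl\|\bigl(\sqrt{\pi_a}\,K_{ab}\,\sqrt{\pi_b}\bigr)_{a,b}\bigr\|_1 .
\ee
\end{lemma}

\begin{proof}
The function $R$ and its derivatives are shift-invariant, which gives the independence of $\theta$. By homogeneity and shift-invariance, $R$ equals $\rho/(u+v)$ at the point with coordinates $u$ on $A$ and $v$ on $B$. Differentiating in $u$ and $v$ gives \eqref{sum rules}.

We recall a classical concavity property. Let $F$ be a real rational function, homogeneous of degree one, with no pole on the positive orthant. Suppose that $F$ is finite, with $\Im F\geq0$, when all variables have positive imaginary part. Then $F$ is concave on the positive orthant. Indeed, fix a positive vector $z$ and a real vector $\xi$. The real rational function $\zeta\mapsto F(\xi+\zeta z)$ maps the upper half-plane to its closure. It therefore has the form $c_0+c_1\zeta-\sum_jr_j/(\zeta-t_j)$ with $r_j\geq0$. It also equals $\zeta F(z+\xi/\zeta)$. Comparing the coefficients of $1/\zeta$ at infinity, we get
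\[
\tfrac12\sum_{x,y}\xi_x\xi_y\,\partial_x\partial_yF(z)=-\sum_jr_j\leq0 .
\]

We apply this twice. The first function is $F=p/q$. It has $\Im F\geq0$, since otherwise $w=-F(z)$ would contradict the stability of $p+wq$. So $F$ is positive and concave, and $R=1/F$ is convex. Hence the matrix $C=(C_{xy})$ is positive semidefinite.

The second function is $G(y)=R(1/y)$, where $1/y=(1/y_x)_{x\in\Lambda}$. It is homogeneous of degree one. If $y$ has coordinates in the upper half-plane, then $1/y$ has coordinates in the lower one. There $p,q\neq0$ and $\Im F\leq0$, because the coefficients are real. Thus $\Im G\geq0$, and $G$ is concave. With $z=1/y$ we have
\[
\frac{\partial^2G}{\partial y_x\partial y_{x'}}=z_x^2z_{x'}^2\,\partial_x\partial_{x'}R+2\delta_{x,x'}\,z_x^3\,\partial_xR .
\]
Taking $z=z^\theta$, we obtain the matrix inequalities
\[
0\leq C\leq 2\,{\rm diag}\bigl(\pi_x/z^\theta_x\bigr)\qquad\text{for every }\theta\in(0,1).
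\]
In particular $\pi_x\geq0$. We let $\theta\to1$ in the $A\times A$ block and $\theta\to0$ in the $B\times B$ block. The Cauchy--Schwarz inequality for $C$ then shows that, for $f\in\bbR^A$ and $g\in\bbR^B$,
\[
\Bigl|\sum_{a,b}f_aC_{ab}g_b\Bigr|\leq2\Bigl(\sum_a\pi_af_a^2\Bigr)^{1/2}\Bigl(\sum_b\pi_bg_b^2\Bigr)^{1/2}.
\]
This means that $C_{ab}=2\sqrt{\pi_a}\,W_{ab}\sqrt{\pi_b}$ for a matrix $W$ of operator norm at most one. The bound \eqref{trace bound} is the duality between this norm and the trace norm.
\end{proof}

In order to use (S2) we replace each site $x$ by $2s_x$ sites of spin $\frac12$, and we couple each copy of $a$ to each copy of $b$ with strength $J_{ab}$. We call this the \emph{split model}. We write $\hat\Lambda$ for its set of $2M_1$ sites and $\hat H$ for its Hamiltonian. The monomials $z^I=\prod_{i\in I}z_i$, $I\subset\hat\Lambda$, form an orthonormal basis.

The operator $H$ is the restriction of $\hat H$ to the polynomials that are symmetric in the copies of each site; the identification consists in equating the variables of these copies. The lowest eigenvector $\hat\psi_M$ of $\hat H$ in the sector $M$ is unique and positive, hence symmetric. So it has energy $E(M)$ and it is identified with $\psi_M$.

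\begin{lemma}\label{lem semigroup}
For $t\geq0$, the operator $\e{-t\hat H}$ preserves stability. This remains true for polynomials that depend on further variables, with degree at most one in each.
\end{lemma}

\begin{proof}
By Trotter's formula and (S1), it is enough to consider a single bond $ij$; the result cannot be zero since all operators are invertible. By \eqref{diff op}, the interaction is a non-negative multiple of $\frac14-Q$. Here $Q$ is the projection that annihilates $1$ and $z_iz_j$, and that sends both $z_i$ and $z_j$ to $\frac12(z_i+z_j)$. For $\tau\geq0$, the symbol of $\e{\tau Q}$ is the product of $\prod_{k\neq i,j}(z_k+v_k)$ and of
\[
P=(z_i+v_i)(z_j+v_j)+\mu(z_i+z_j)(v_i+v_j),\qquad \mu=\tfrac12({\rm e}^{\tau}-1).
\]
We have
\[
4P=(1+\mu)(z_i+z_j+v_i+v_j)^2-(z_i+v_i-z_j-v_j)^2-\mu(z_i+z_j-v_i-v_j)^2 .
\]
So $P$ is a real quadratic form with only one positive square. Let $\xi$ be a real vector and $\eta$ a positive vector, so that $P(\eta)>0$. If $P(\xi+\ii\eta)=0$, then $\xi$ and $\eta$ are $P$-orthogonal and $P(\xi)=P(\eta)$. This would make $P$ positive definite on a plane, which is impossible. Thus $P$ is stable, and (S2) applies.
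\end{proof}

\begin{proof}[Proof of Theorem \ref{thm pairs}]
For $M\geq M_0$ the vector $\psi_M$ has total spin $M$, so it is annihilated by $S^+_{\rm tot}$. Hence $\psi_M$ and its derivatives are shift-invariant.

Let $N=M_1-M\geq1$. The elementary symmetric polynomials $e_N$ are stable, as one sees by applying (S1) to $\prod_i(z_i+s)$. So $e_N(z,cw)=e_N(z)+cw\,e_{N-1}(z)$ is stable for all $c>0$, where $z=(z_i)_{i\in\hat\Lambda}$. We apply $\e{-t(\hat H-E(M))}$ to this polynomial, with the choice $c=c'\e{t(E(M+1)-E(M))}$. By Lemma \ref{lem semigroup} the result is stable. As $t\to\infty$ it converges to $\gamma\hat\psi_M+c'\gamma'w\,\hat\psi_{M+1}$, where $\gamma,\gamma'>0$ because all vectors have positive coefficients. We choose $c'=\gamma/\gamma'$ and we equate the variables of the copies. By (S1), $\psi_M+w\psi_{M+1}$ is stable.

In particular $\psi_M$ is stable. Fix the variables other than $z_x$ in the upper half-plane. The zeros of $\psi_M$ in $z_x$ then lie in the closed lower half-plane, so $\Im(\partial_x\psi_M/\psi_M)\leq0$ when $\Im z_x>0$. This ratio therefore differs from $-1/w$ whenever $\Im w>0$, and $\psi_M+w\,\partial_x\psi_M$ is stable. Finally, $\partial_x\psi_M\neq0$ since every monomial of degree $N$ occurs in $\psi_M$.
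\end{proof}

\section{Proofs}\label{sec proofs}

Theorems \ref{thm symmetric} and \ref{thm disorder} both come from evaluating the eigenvalue equation at the points $z^\theta$. This amounts to pairing it with a N\'eel product state, as in the mixed estimator of Monte Carlo methods.

Let $M_0\leq M<M_1$ and $p=\psi_M$, normalised so that $p(z^\theta)=1$. We put $\varphi_x=\partial_xp(z^\theta)$. At the point with coordinates $u$ on $A$ and $v$ on $B$, $p$ equals $(u+v)^{M_1-M}$. Therefore
\be\label{phi sums}
\sum_a\varphi_a=\sum_b\varphi_b=M_1-M .
\ee
Let $(p,q)$ be admissible. We apply \eqref{diff op} to $q=Rp$ and we subtract $R\,Hp=E(M)q$. Since $z_a+z_b=1$ at $z^\theta$, the Leibniz rule gives
\be\label{identity}
\bigl(H-E(M)\bigr)q\,(z^\theta)=\sum_{a,b}J_{ab}\Bigl[\pi_a\bigl(s_B-\tfrac12\varphi_b\bigr)+\pi_b\bigl(s_A-\tfrac12\varphi_a\bigr)+\tfrac12C_{ab}\Bigr],
\ee
in the notation of Lemma \ref{lem hessian}. The first two terms give the classical energy, and Lemma \ref{lem hessian} controls the third.

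\begin{proof}[Proof of Theorem \ref{thm symmetric}]
We take $q=\psi_{M+1}$, normalised so that $\rho=1$. The left side of \eqref{identity} is then $E(M+1)-E(M)$. By uniqueness, $p$ and $q$ are invariant under the symmetry group. So \eqref{sum rules} and \eqref{phi sums} give
\[
\pi_a=\frac1{|A|},\qquad\pi_b=\frac1{|B|},\qquad\varphi_a=\frac{M_1-M}{|A|},\qquad\varphi_b=\frac{M_1-M}{|B|}.
\]
The first two terms of \eqref{identity} add up to $\bar J\bigl(s_B|B|+s_A|A|-(M_1-M)\bigr)=\bar JM$. Using $\sum_{a,b}C_{ab}=2$, we arrive at
\[
E(M+1)-E(M)=\bar J(M+1)+\tfrac12\sum_{a,b}(J_{ab}-\bar J)\,C_{ab}.
\]
The theorem follows from \eqref{trace bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lattice}]
The even translations show that the couplings are symmetric. We have $|A|=|B|=\frac12L^d$, $\bar J=4dL^{-d}$, and $\bar JM_0=2d(s_A-s_B)$. So we need to check that $\|J-\bar J\|_1/|A|\leq\kappa_d$.

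The adjacency matrix of the torus has eigenvalues $\lambda_k=2\sum_{i=1}^d\cos(2\pi k_i/L)$, $k\in\Lambda$. They are the singular values of $J$, taken with both signs. Subtracting $\bar J$ removes the singular value $2d$, which belongs to the constant vectors, and it leaves the others unchanged. Hence
\be\label{norm}
\frac{\|J-\bar J\|_1}{|A|}=\frac1{L^d}\sum_{k}|\lambda_k|-\frac{4d}{L^d}.
\ee
The average of $\lambda_k^2$ is $2d$, so this is at most $\sqrt{2d}$.

For $d=2$ we compute the sum. We have
\[
|\lambda_k|=4\,\bigl|\cos\tfrac\pi L(k_1+k_2)\bigr|\,\bigl|\cos\tfrac\pi L(k_1-k_2)\bigr| .
\]
Modulo $L$, the pair $(k_1+k_2,k_1-k_2)$ runs twice over the pairs of equal parity. The sums of $|\cos(\pi r/L)|$ over the even and over the odd residues $r$ are, in some order, $\cot(\pi/L)$ and $1/\sin(\pi/L)$. Therefore
\[
\sum_k|\lambda_k|=8\Bigl(\cot^2\frac\pi L+\frac1{\sin^2(\pi/L)}\Bigr)=8+16\cot^2\frac\pi L\leq8+\frac{16L^2}{\pi^2},
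\]
and \eqref{norm} is at most $16/\pi^2$.

The last claim holds because $\kappa_d<d$ for $d\geq2$, and $\kappa_1<2$.
\end{proof}

Without symmetry the numbers $\varphi_a$ are unknown. We derive an inequality for them from the second admissible pair, and we conclude by a continuity argument.

\begin{proof}[Proof of Theorem \ref{thm disorder}]
Let $M=M_0$, so that $p=\psi_{M_0}$ has degree $2s_B|B|$. When the variables on $A$ vanish, $p$ reduces to the monomial $\prod_bz_b^{2s_B}$. Evaluating at $z^0$, we get $\varphi_b=2s_B$ for all $b$. Evaluating at $z^1$, we see that $\varphi_a$ is a weighted average of exponents of $z_a$, so $0\leq\varphi_a\leq2s_A$. Let
\[
t=\min_{a\in A}\Bigl(1-\frac{\varphi_a}{2s_A}\Bigr)\in[0,1].
\]
The trace norm of a matrix is at most the sum of the Euclidean norms of its rows. So \eqref{trace bound}, \eqref{sum rules} and \eqref{fields} give, for any admissible pair $(p,q)$,
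\[
\Bigl|\tfrac12\sum_{a,b}J_{ab}C_{ab}\Bigr|\leq\sum_a\sqrt{\pi_a}\Bigl(\sum_bJ_{ab}^2\pi_b\Bigr)^{1/2}\leq\sqrt\rho\,\Bigl(\sum_b\pi_b\sum_aJ_{ab}^2\Bigr)^{1/2}\leq\rho\nu .
\]
The first term of \eqref{identity} vanishes, and we obtain
\be\label{lower}
\bigl(H-E(M_0)\bigr)q\,(z^\theta)\geq\rho\,(h_Bt-\nu).
\ee
With $q=\psi_{M_0+1}$ this reads
\be\label{gap t}
\Delta_\Lambda\geq h_Bt-\nu .
\ee

Next, let $c\in A$ be a site where the minimum defining $t$ is attained, and let $q=\partial_cp$. For this pair, $\rho=\varphi_c=2s_A(1-t)$ and $\pi_b=2s_B\varphi_c-\partial_c\partial_bp(z^\theta)$. From \eqref{diff op},
\[
\bigl(H-E(M_0)\bigr)\partial_cp=[H,\partial_c]\,p=\sum_bJ_{cb}\bigl[s_B\partial_c+s_A\partial_b-(z_c+z_b)\partial_c\partial_b\bigr]p .
\]
At $z^\theta$ this equals $\sum_bJ_{cb}(2s_As_Bt+\pi_b)$. Since $J_{cb}\leq\nu$, it is at most $2s_Ah_At+\nu\rho$. Comparing with \eqref{lower} and dividing by $2s_A$, we get $h_At\geq(1-t)(h_Bt-2\nu)$, that is,
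\be\label{quadratic}
h_Bt^2-(h_B-h_A+2\nu)\,t+2\nu\geq0 .
\ee
The left side is smallest at
\[
t_*=\frac{h_B-h_A+2\nu}{2h_B}.
\]
Its value there is negative, because the hypothesis gives $(\sqrt{h_B}-\sqrt{2\nu})^2>h_A$. We have shown that $t\neq t_*$ for all connected couplings that satisfy \eqref{fields}.

Consider now the constant couplings $J^0_{ab}=h_B/(s_A|A|)$. Summing the first two conditions of \eqref{fields} for $J$ gives
\be\label{ratio}
\frac{s_B|B|}{s_A|A|}\leq\frac{h_A}{h_B},
\ee
and the last two give $h_B\leq s_A\nu\sqrt{|A|}$. It follows that $J^0$ satisfies \eqref{fields} with the same constants. So does $(1-r)J^0+rJ$ for $r\in[0,1]$, by convexity. These couplings are connected, so $E(M_0)$ is simple in its sector and $t$ depends continuously on $r$.

At $r=0$ the couplings are symmetric, and \eqref{phi sums} and \eqref{ratio} give
\[
t=1-\frac{s_B|B|}{s_A|A|}\geq\frac{h_B-h_A}{h_B}>t_* .
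\]
The last step uses $2\nu<(\sqrt{h_B}-\sqrt{h_A})^2\leq h_B-h_A$. Since $t$ cannot cross $t_*$, we have $t>t_*$ at $r=1$. Then \eqref{gap t} gives $\Delta_\Lambda\geq h_Bt_*-\nu=\frac12(h_B-h_A)$.
\end{proof}

For Theorem \ref{thm decay} we must also bound the excitations that do not change $M$. The convexity statement in the next lemma is known, see \cite{Wei}. The inequality for two variables that we use in the proof is the simplest case of the Rayleigh criterion of \cite{Bra}.

\begin{lemma}\label{lem neutral}
Let $|M|<M_1$ and $\Gamma=E(M+1)+E(M-1)-2E(M)$. Then $\Gamma\geq0$, and every eigenvalue of $H$ in the sector $M$ other than $E(M)$ is at least $E(M)+\frac12\Gamma$.
\end{lemma}

\begin{proof}
It is enough to prove this for $\hat H$. Let $K_t(I,I')$ be the matrix of $\e{-t\hat H}$ in the basis $z^I$; it is symmetric and non-negative. By Lemma \ref{lem semigroup}, the polynomial
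\[
\e{-t\hat H}\prod_{i\in\hat\Lambda}(z_i+v_i)=\sum_{I,I'}K_t(I,I')\,z^Iv^{\hat\Lambda\setminus I'}
\]
is stable. Fix a set $I_0$ with $M_1-M-1$ elements and two distinct sites $i,j\notin I_0$. Put
\[
I_1=I_0\cup\{i\},\qquad I_2=I_0\cup\{j\},\qquad I_3=I_0\cup\{i,j\},\qquad k_{mn}=K_t(I_m,I_n).
\]
For $l\in I_0$ we differentiate in $z_l$ and set $v_l=0$. For $l\notin I_3$ we differentiate in $v_l$ and set $z_l=0$. We also set $v_j=1$ and $v_i=v\in\bbR$. By (S1), and since $k_{33}>0$, this leaves the stable polynomial
\[
k_{00}v+(k_{11}+k_{12}v)\,z_i+(k_{12}+k_{22}v)\,z_j+k_{33}\,z_iz_j .
\]
A real stable polynomial $c_0+c_1z_i+c_2z_j+c_3z_iz_j$ with $c_3\neq0$ satisfies $c_1c_2\geq c_0c_3$. Indeed, its zero in $z_j$ has imaginary part $(c_0c_3-c_1c_2)\,\Im z_i/|c_2+c_3z_i|^2$. So we have
\[
(k_{11}+k_{12}v)(k_{12}+k_{22}v)\geq k_{00}k_{33}\,v\qquad\text{for all }v\in\bbR .
\]
The discriminant in $v$ is therefore non-positive, which means that
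\be\label{triangle}
\sqrt{k_{11}k_{22}}-k_{12}\ \leq\ \sqrt{k_{00}k_{33}}\ \leq\ \sqrt{k_{11}k_{22}}+k_{12}.
\ee

The numbers $k_{11},k_{22},k_{12}$ are at most $\e{-tE(M)}$. Because the lowest eigenvectors are positive, $\sqrt{k_{00}k_{33}}$ lies between two positive multiples of $\e{-t(E(M)+\Gamma/2)}$. Letting $t\to\infty$ in the second inequality of \eqref{triangle}, we get $\Gamma\geq0$.

Let $\Omega$ be $\hat\psi_M$ normalised to unit length, with components $\Omega(I)>0$. For $m=1,2$ let
\[
u_m=\frac{\e{-t(\hat H-E(M))/2}z^{I_m}}{\Omega(I_m)}=\Omega+\eps_m .
\]
Here $\eps_m$ is orthogonal to $\Omega$, and it tends to $0$ as $t\to\infty$. The first inequality of \eqref{triangle} gives
\[
\|\eps_1-\eps_2\|^2-\bigl(\|u_1\|-\|u_2\|\bigr)^2=2\bigl(\|u_1\|\|u_2\|-\langle u_1,u_2\rangle\bigr)=O\bigl({\rm e}^{-t\Gamma/2}\bigr).
\]
Since $\|u_m\|^2=1+\|\eps_m\|^2$, we have
\[
\bigl|\|u_1\|-\|u_2\|\bigr|\leq\tfrac12\bigl(\|\eps_1\|+\|\eps_2\|\bigr)\|\eps_1-\eps_2\| .
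\]
It follows that $\|\eps_1-\eps_2\|=O({\rm e}^{-t\Gamma/4})$.

Now let $\chi$ be a real eigenvector in the sector $M$, orthogonal to $\Omega$, with eigenvalue $E(M)+\gamma$. Then
\[
\langle\chi,\eps_1-\eps_2\rangle=\e{-t\gamma/2}\Bigl(\frac{\chi(I_1)}{\Omega(I_1)}-\frac{\chi(I_2)}{\Omega(I_2)}\Bigr).
\]
If $\gamma<\frac12\Gamma$, the bracket must vanish for all choices of $I_0,i,j$. Any two sets of the same size are linked by exchanges of single elements, so $\chi$ would be a multiple of $\Omega$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm decay}]
(a) We measure the eigenvalues of $H-hS^3_{\rm tot}$ from that of $\psi_{M_0}$, and we distinguish three cases.
\begin{itemize}
\item In a sector $M<M_0$ they are at least $h(M_0-M)\geq h$. The value $h$ is attained for $M=M_0-1$, since $E(M_0-1)=E(M_0)$.
\item In a sector $M>M_0$ they are at least $(M-M_0)(\Delta_\Lambda-h)$, by the convexity in Lemma \ref{lem neutral}. The value $\Delta_\Lambda-h$ is attained for $M=M_0+1$.
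\item In the sector $M_0$ we have $\Gamma=\Delta_\Lambda$. By Lemma \ref{lem neutral}, the eigenvalues other than that of $\psi_{M_0}$ are at least $\frac12\Delta_\Lambda\geq\min(h,\Delta_\Lambda-h)$.
\end{itemize}

(b) We use the exponential clustering theorem of Hastings and Koma \cite{HK} and of Nachtergaele and Sims \cite{NS}. It concerns a Hamiltonian on the torus that is a sum of on-site and nearest-neighbour terms of norm at most $\lambda'$, and that has a unique ground state with a gap at least $\gamma$. It states that this ground state satisfies the first bound in (b), with constants that depend only on $d,\lambda',\gamma$. By (a), it applies to $H-\frac12\Delta S^3_{\rm tot}$ with $\gamma=\frac12\Delta$, and the ground state is $\psi_{M_0}$.

We have $\langle S^1_x\rangle_\Lambda=0$ because $\psi_{M_0}$ lies in a single sector. This gives the upper bound on the transverse correlation. The case $x=0$ of the lower bound is clear. For $x\neq0$, we have $\langle S^1_0S^1_x\rangle_\Lambda=\frac14\langle S^+_0S^-_x+S^-_0S^+_x\rangle_\Lambda$. In the sector $M_0$, the operator $\sigma_0\sigma_xS^+_0S^-_x$ is non-zero and it has non-negative elements in the basis of monomials. Since $\psi_{M_0}$ has strictly positive coefficients, the correlation has the sign of $\sigma_0\sigma_x=(-1)^{\|x\|}$.
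\end{proof}

\subsection*{Remark}
We expect an optical gap for every periodic ferrimagnet, but we have not proved this. Among the uniform models on $\bbZ^d$, the only case that \eqref{optical} leaves open is the chain with $s_A-s_B=\frac12$. For the spins $(1,\frac12)$ its gap is numerically close to $1.759$ \cite{YBM}, while the spin-wave value is $1$. The quantum correction is thus positive, and our estimate bounds only its modulus. If one could show that $\sum_{a,b}J_{ab}C_{ab}\geq0$ for the pair $(\psi_{M_0},\psi_{M_0+1})$, then spin-wave theory would give a lower bound on $\Delta_\Lambda$ for all symmetric couplings.

\end{document}
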